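\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Uniform boundedness for Misiurewicz parameters]
{Uniform boundedness of preperiodic points for Misiurewicz parameters}
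\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_0$ be a Misiurewicz parameter of type $(m,n)$, so that the critical point
of $z^2+c_0$ enters a cycle of length $n$ after $m$ steps.
For all $m\geq 9$ and $n\geq 1$, we determine the preperiodic points of $z^2+c_0$
that are rational over $\QQ(c_0)$. We also prove that an extension of $\QQ(c_0)$
of degree $e$ contains at most $2(m+n)+B(e)$ preperiodic points, where $B(e)$ is
explicit and depends only on $e$. These are dynamical counterparts of the bounds for
the torsion of a CM elliptic curve over its field of moduli.
The main step is to show that the absolute Galois group of $\QQ$ acts transitively on the
parameters of type $(m,n)$ equipped with marked cycles of prescribed lengths,
in a range of lengths proportional to $2^m n$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f_c(z):=z^2+c$, and write $f_c^k$ for its $k$-th iterate.
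A point $z$ is \emph{preperiodic} if $f_c^{\tau}(z)$ is periodic for some $\tau\geq 0$,
and the least such $\tau$ is the \emph{tail length} of $z$. Set
\[ a_i=a_i(c):=f_c^i(0)\in\ZZ[c] \quad\text{for } i\geq 0 .\]
Given $m\geq 2$ and $n\geq 1$, a number $c_0$ is a \emph{Misiurewicz parameter of type} $(m,n)$
if $0$ has tail length $m$ under $f_{c_0}$ and $a_m(c_0)$ has exact period $n$.
We call the orbit of $a_m(c_0)$ the \emph{postcritical cycle}.
The parameters of type $(m,n)$ are the roots of a monic polynomial $G_{m,n}\in\ZZ[c]$,
which is conjectured to be irreducible over $\QQ$.

Following Baker and DeMarco \cite{BD13}, one regards postcritically finite maps as dynamical
analogues of elliptic curves with complex multiplication (CM).
Benedetto and Goksel \cite{BG1,BG2,BG3} have tested this analogy on Li's theorem \cite{Li21}
that a difference of singular moduli is never a unit. Their main non-unit results are conditional
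on the irreducibility of $G_{m,n}$, because there is no dynamical substitute for the
theory that describes the Galois action on CM curves and their torsion points.
A basic consequence of that theory is Parish's theorem \cite{Par89}: a CM elliptic curve defined
over its field of moduli $\QQ(j)$ has at most six torsion points over $\QQ(j)$,
however large the degree of $j$ may be. (See \cite{BC20} for extensions of the field of moduli.)
In this paper we study the corresponding dynamical question.

\begin{question}
\label{question:main}
Let $c_0$ be a Misiurewicz parameter, and let $K=\QQ(c_0)$.
Which preperiodic points of $f_{c_0}$ lie in $K$? How many can lie in an extension of $K$
of a given degree?
\end{question}

The field $K$ always contains the $2(m+n)-3$ preperiodic points $\pm a_i(c_0)$.
Our main result says that the number of other points is bounded independently of $c_0$.

\begin{thm}
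\label{thm:main}
Let $m\geq 9$ and $n\geq 1$. Let $c_0$ be a Misiurewicz parameter of type $(m,n)$,
and let $K=\QQ(c_0)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The preperiodic points of $f_{c_0}$ in $K$ are exactly the points $\pm a_i(c_0)$ for $i\geq 0$,
together with $\pm(1-a_m(c_0))$ if $n=1$.
\item If $[L:K]\leq e$, then $f_{c_0}$ has at most
\[ 2(m+n)+8e^3+2^{e^2+1} \]
preperiodic points in $L$. If also $e\leq (2^{m-8}-1)n$, it has at most $2(m+n)+10e^3$.
\end{enumerate}
\end{thm}

The extra point $1-a_m(c_0)$ for $n=1$ is the second fixed point.
We will deduce Theorem~\ref{thm:main} from the following description of the Galois action
on periodic points.

\begin{thm}
\label{thm:Galois}
Let $m\geq 8$ and $n\geq 1$, and set $\kappa=(2^{m-8}-1)n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $r\geq 0$, and let $k_1,\dots,k_r\geq 1$ satisfy $k_1+\dots+k_r\leq\kappa$.
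Consider the tuples $(c_0,z_1,\dots,z_r)$ in which $c_0$ has type $(m,n)$, each $z_i$ has
exact period $k_i$ under $f_{c_0}$, and the cycles of the $z_i$ are different from one another
and from the postcritical cycle. Any two such tuples are conjugate under $\Gal(\Qbar/\QQ)$.
\item Suppose that $m\geq 9$. Let $c_0$ have type $(m,n)$, and let $K=\QQ(c_0)$.
Let $z$ be a point of any exact period $k$, outside the postcritical cycle.
If $[K(z):K]\leq\kappa$, then $z$ is conjugate over $K$ to every point of exact period $k$
outside the postcritical cycle.
\end{enumerate}
\end{thm}

For example, if $2^k\leq\kappa$, then the Galois group of $f_{c_0}^k(z)-z$ over $\QQ(c_0)$
consists of all permutations of the roots that commute with $f_{c_0}$ and fix the postcritical ones.
Our interest is in $r\geq 1$, but the proof also covers $r=0$, where part (a) says that $G_{m,n}$ is
irreducible. Thus no irreducibility hypothesis is needed in this paper.

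Theorem~\ref{thm:main} is a form of the uniform boundedness conjecture of Morton and Silverman \cite{MS94}
in which degrees are measured from the field of moduli. It would not follow from that conjecture,
since $[K:\QQ]$ grows exponentially with $m+n$.
For the same reason, it is not covered by the bounds of Benedetto \cite{Ben07} or of
Rajagopal and Zhang \cite{RZ}, which grow with $[L:\QQ]$.
Over a fixed number field, Zhang \cite{Zha26} has recently proved uniform boundedness for
$z^d+c$ with $d\geq 4$, and Looper \cite{Loo21} has treated $d=2$ under a generalization of the $abc$ conjecture.
As for Theorem~\ref{thm:Galois}, Bousch \cite{Bou92} computed the Galois action on periodic points
when $c$ is transcendental, and Krumm \cite{Kru} showed that it persists for all but finitely many
$c\in\QQ$ in periods $5,6,7,9$. Goksel \cite{Gok19,Gok20} and Buff, Epstein, and Koch \cite{BEK}
determined the factorization of $G_{m,n}$ at the prime $2$, and so proved that it is irreducible
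for $n\leq 3$.

Our proof starts from that $2$-adic information. We view the tuples in Theorem~\ref{thm:Galois}(a)
as points on a curve, which is irreducible by Bousch's theorem. Modulo $2$, applying $f_c$ to the
marked points has the same effect on their differences as applying Frobenius.
As a result, each orbit under Galois and $f_c$ is a union of packets of about $2^{m-1}n$ points,
and each packet lies on a single $2$-adic analytic disc.
A determinant estimate then shows that the orbit must contain every packet.
This estimate is an instance of the method of Bombieri and Pila \cite{BP89}, in the $p$-adic form due to
Heath-Brown \cite{HB02}. The idea of playing congruences among conjugates against the product
formula is familiar from Dobrowolski \cite{Dob79} and from Bombieri and Zannier \cite{BZ01}.
We have not optimized the constants. However, the method needs large packets, and we prove nothing
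for the remaining small values of $m$, or for parameters whose critical point is periodic.

The paper is organized as follows. Section~\ref{sec:prelim} collects the local facts we need
and introduces the curve and its packets. Section~\ref{sec:transitive} contains the determinant
estimate and the proof of Theorem~\ref{thm:Galois}(a). In Section~\ref{sec:small}, the same estimate
shows that a periodic point of small degree comes from one over a function field, which gives
Theorem~\ref{thm:Galois}(b). In Section~\ref{sec:mainproof}, we control the strictly preperiodic points
by a local argument and prove Theorem~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prelim}
All logarithms are to the base $2$. Fix embeddings of $\Qbar$ in $\CC$ and in $\CC_2$.
Let $|\cdot|$ be the complex absolute value, and let $v$ be the valuation on $\CC_2$ with $v(2)=1$.
Write $\calO$ for its valuation ring and $\mm$ for the maximal ideal of $\calO$.
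Let $W\subset\calO$ be the ring of integers of the completion of the maximal unramified
extension $\QQ_2^{\mathrm{nr}}$, and let $I\subset\Gal(\Qbar/\QQ)$ be the inertia group of $v$.
Given $m\geq 2$ and $n\geq 1$, set
\[ q:=\begin{cases} 2^{m-1} & \text{if } n\nmid m-1,\\ 2^{m-1}-1 & \text{if } n\mid m-1,\end{cases}
\qquad\text{and}\qquad N:=nq .\]
Let $\nu(k):=\sum_{j|k}\mu(k/j)2^j$ be the number of points of exact period $k$ when $c$ is
transcendental. It is a positive multiple of $k$. We quote two known results.

\begin{thm}[\cite{Bou92}, Chapter 3; see also \cite{Mor98}]
\label{thm:Bousch}
For every $k\geq 1$, the Galois group of $f_c^k(z)-z$ over $\CC(c)$ is the group of all
permutations of the roots that commute with $f_c$.
\end{thm}

\begin{prop}[\cite{HT15}]
\label{prop:count}
There are exactly $q\nu(n)/2$ Misiurewicz parameters of type $(m,n)$.
\end{prop}

If $\varrho$ is the largest absolute value on a finite orbit of $f_c$, then $\varrho^2\leq\varrho+|c|$.
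Hence preperiodic points are $O(|c|^{1/2})$ as $c\to\infty$. It also follows that if $c_0$ is a
Misiurewicz parameter, then $c_0$ and all preperiodic points of $f_{c_0}$ have absolute value at most $2$.
They are all algebraic integers. We will often use the congruence
\begin{equation}
\label{eq:frob}
f_c^t(y)-f_c^t(y')\equiv (y-y')^{2^t} \pmod 2 \quad\text{in } \ZZ[c,y,y'] .
\end{equation}

In the next two lemmas, $c_0$ has type $(m,n)$, we write $f=f_{c_0}$ and $a_j=a_j(c_0)$, and $E$
is the completion of $\QQ_2^{\mathrm{nr}}(c_0)$.

\begin{lemma}
\label{lemma:periodic}
The roots of $f^k(z)-z$ are simple and lie in $E$. Each residue class of $\calO$ contains exactly
one periodic point of $f$.
\end{lemma}

\begin{proof}
The derivative of $f^k(z)-z$ is congruent to $1$ modulo $2$. So the roots are distinct modulo $\mm$,
and they lie in $E$ by Hensel's lemma. Every residue class is periodic, because the reduction of $f$
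permutes each finite field containing the residue of $c_0$.
\end{proof}

Let $p_j$ be the periodic point congruent to $a_j$ modulo $\mm$. Then $f(p_j)=p_{j+1}$, and
$p_j=a_j$ for $j\geq m$. Thus the $p_j$ form the postcritical cycle. Set
\[ w_j:=a_j-p_j \qquad\text{and}\qquad \pi:=p_0 .\]
The following lemma is essentially contained in \cite{Gok19,Gok20,BEK}. We include a proof of the
form we need.

\begin{lemma}
\label{lemma:inertia}
We have $p_{m-1}=-a_{m-1}$, and $v(w_j)=2^j/q$ for $0\leq j\leq m-1$.
Exactly $q$ parameters of type $(m,n)$ are congruent to $c_0$ modulo $\mm$, and they form
one orbit of $I$. In particular, $\pi$ is a uniformizer of $E$.
\end{lemma}

\begin{proof}
The point $a_{m+n-1}=-a_{m-1}$ is periodic and congruent to $a_{m-1}$. So $p_{m-1}=-a_{m-1}$
and $w_{m-1}=-2p_{m-1}$. Let $\epsilon=v(\pi)$, which is positive and finite.
Then $v(p_j)=\epsilon$ if $n\mid j$, and $v(p_j)=0$ otherwise. We have
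\[ w_0=-\pi, \qquad w_1=-\pi^2, \qquad w_{j+1}=w_j(w_j+2p_j). \]
If $v(w_j)\geq v(2p_j)$ for some $1\leq j\leq m-2$, then
$v(w_{m-1})\geq 2\epsilon+1>v(2p_{m-1})$, which is false.
Therefore $v(w_j)=2^j\epsilon$ for $j\leq m-1$. Taking $j=m-1$ gives
$2^{m-1}\epsilon=1+v(p_{m-1})$, that is, $\epsilon=1/q$.

Since $\pi\in\ZZ[c_0]$, the $I$-orbit of $c_0$ has at least $q$ elements, all of type $(m,n)$ and
congruent to $c_0$. On the other hand, in $\ZZ[c]$ we have
\[ a_{m+n-1}(c)+a_{m-1}(c)\equiv a_n(c)^{2^{m-1}} \quad\text{and}\quad a_n'(c)\equiv 1 \pmod 2 .\]
So $a_{m+n-1}(c)+a_{m-1}(c)$ has at most $2^{m-1}$ roots congruent to $c_0$.
If $n\mid m-1$, one of them is a root of $a_n(c)$ and is not a Misiurewicz parameter.
Hence at most $q$ of them have type $(m,n)$.
\end{proof}

We now introduce marked cycles. Fix positive integers $k_0,k_1,\dots,k_r$ with $k_0=n$, and let
\[ M:=k_0+k_1+\dots+k_r .\]
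A \emph{marking} of $f_c$ is a tuple $(z_0,\dots,z_r)$ of points in different cycles, with $z_i$
of exact period $k_i$. Let $b\leq 2^M$ be the number of markings when $c$ is transcendental.
By Lemma~\ref{lemma:periodic}, a Misiurewicz parameter also has $b$ markings. We assume that $b>0$.
The $M$ \emph{coordinates} of a marking are
\[ z_{i,j}:=f_c^j(z_i) \quad\text{for } 0\leq i\leq r \text{ and } j\in\ZZ/k_i\ZZ .\]
We write $x:=z_{0,0}$, so that $c=z_{0,1}-x^2$.

By Theorem~\ref{thm:Bousch}, the markings for transcendental $c$ are all conjugate over $\CC(c)$.
They therefore define an absolutely irreducible curve $Y\subset\mathbb{A}^M$ over $\QQ$, which is finite
of degree $b$ over the $c$-line. By the implicit function theorem, over a small neighborhood of a
Misiurewicz parameter the curve $Y$ consists of $b$ disjoint analytic graphs, one through each marking.
Let $F$ be the automorphism of $Y$ that replaces each $z_i$ by $f_c(z_i)$. It permutes the coordinates.

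\begin{defin}
\label{def:packet}
Let $\Omega\subset Y(\Qbar)$ be the set of markings for which $c$ has type $(m,n)$ and $x$ lies in the
postcritical cycle. Let $\Gamma$ be the group of permutations of $\Omega$ generated by
$\Gal(\Qbar/\QQ)$ and $F$.
The \emph{position} of a point of $\Omega$ is the class $j\in\ZZ/n\ZZ$ for which $x=p_j$.
Its \emph{label} is the reduction modulo $\mm$ of the vector $(z_{i,j}-x)_{i,j}$.
A \emph{packet} is the set of all points of $\Omega$ with the same label as a given one.
\end{defin}

The Galois group commutes with $F$. It preserves positions, because $p_j=a_j(c)$ for $j\geq m$,
whereas $F$ increases positions by $1$. By Proposition~\ref{prop:count}, we have
\begin{equation}
\label{eq:size}
\#\Omega=\frac{q\nu(n)}{2}\cdot\frac{nb}{\nu(n)}=\frac{Nb}{2}.
\end{equation}
Let $R_\delta$ be the space of functions on $Y$ given by polynomials over $\QQ$ of degree at most $\delta$
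in the coordinates. The norm to $\QQ[c]$ of such a function has degree at most $\delta b/2$. Hence
\begin{equation}
\label{eq:zeros}
\text{a nonzero element of $R_\delta$ has at most $\frac{\delta}{N}\,\#\Omega$ zeros in $\Omega$.}
\end{equation}

\begin{prop}
\label{prop:packets}
Let $\Pi$ be a packet.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are power series $V_{i,j}\in W[[t]]$ such that $z_{i,j}=x+V_{i,j}(2x)$ on $\Pi$.
In particular, $x$ is injective on $\Pi$.
\item The packet $\Pi$ has exactly $N$ points, and it lies in one orbit of $\Gamma$.
\item For every $P\in\Pi$, the point $F^n(P)$ is a Galois conjugate of $P$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $u_{i,j}=z_{i,j}-x$ and $t=2x$. Then $u_{0,0}=0$, and the other $M-1$ quantities $u_{i,j}$ satisfy
the $M-1$ equations
\[ u_{i,j+1}-u_{0,1}=u_{i,j}^2+t\,u_{i,j} \quad\text{for } (i,j)\neq(0,0). \]
Modulo $(2,t)$, the Jacobian of this system is the linear map given by the left sides. That map is
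injective, since a vector in its kernel has all entries equal to $u_{0,0}=0$.
By Hensel's lemma, the label of $\Pi$ lifts to a solution $(V_{i,j})$ over $W[[t]]$.
At a point of $\Pi$, both $(u_{i,j})$ and $(V_{i,j}(2x))$ solve the system with $t=2x$, and they have the
same reduction. So they are equal, which proves (a).

Let $\sigma$ be a Frobenius element in the decomposition group of $v$. It squares each entry of a label,
and by \eqref{eq:frob}, so does $F$. Thus $\rho:=\sigma^{-1}F$ permutes $\Pi$ and increases positions by $1$.
The group $I$ also permutes $\Pi$, and $\rho$ normalizes its action.

At a point of $\Pi$ of position $0$, we have $x\equiv 0$, and hence $c\equiv u_{0,1}$ modulo $\mm$.
So all such points have the same residue of $c$. Moreover, such a point is determined by $c$,
because $c$ determines $x=p_0$. By Lemma~\ref{lemma:inertia}, these points form one $I$-orbit of size $q$.
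Applying powers of $\rho$, we see that the same holds in every position, and (b) follows.
Finally, $\rho^n(P)=\sigma^{-n}F^n(P)$ lies in $\Pi$ and has the same position as $P$.
It is therefore in the $I$-orbit of $P$, which proves (c).
\end{proof}

\section{A transitivity theorem for marked parameters}
\label{sec:transitive}

Theorem~\ref{thm:Galois}(a) is a consequence of the following result.

\begin{thm}
\label{thm:transitive}
If $M\leq 2^{m-8}n$, then $\Gamma$ acts transitively on $\Omega$.
\end{thm}

The proof uses a determinant estimate twice. The first application produces a function of low degree
that vanishes on a small orbit. Because $Y$ is irreducible, functions of low degree can then take
arbitrary values on that orbit, and the second application shows that this is impossible.

\begin{defin}
\label{def:admissible}
Let $T\subset\Omega$ be nonempty and $\Gamma$-stable, so that $T$ is a union of packets.
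A function $g$ from $T$ to the algebraic integers is \emph{admissible} if it commutes with
$\Gal(\Qbar/\QQ)$, and if on each packet of $T$ it has the form $V(2x)$ for some $V\in\calO[[t]]$.
We set $\|g\|:=\max_{P\in T}|g(P)|$.
\end{defin}

The admissible functions form a ring. By Proposition~\ref{prop:packets}(a), it contains each $2z_{i,j}$,
and hence also $4c$. We have $\|2z_{i,j}\|\leq 4$ and $\|4c\|\leq 8$.

\begin{prop}
\label{prop:det}
Suppose that $T$ consists of $s$ packets. If $g_1,\dots,g_h$ are admissible functions on $T$ that are
linearly independent over $\QQ$, then
\[ \frac hs\leq 1+\log h+\frac2h\sum_{i=1}^h\log\|g_i\| .\]
\end{prop}

\begin{proof}
The space of $\Qbar$-linear relations among the $g_i$ is Galois-stable, so it is spanned by rational
relations and is zero. Hence there are $P_1,\dots,P_h\in T$ for which the algebraic integer
$\Delta=\det(g_i(P_j))$ is nonzero. Every conjugate $\Delta'$ of $\Delta$ is a determinant of the same
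kind, formed with $h$ points of $T$.

Suppose that $h_\Pi$ of those points lie in the packet $\Pi$. The corresponding columns have the form
$\sum_{k\geq 0}(2x(P))^k\,\mathbf{v}_k$, where the vectors $\mathbf{v}_k\in\calO^h$ depend only on $\Pi$.
Expand $\Delta'$ by multilinearity. In a nonzero term, these $h_\Pi$ columns must use distinct
values of $k$. By convexity, then,
\[ v(\Delta')\geq\sum_{\Pi}\binom{h_\Pi}{2}\geq A, \quad\text{where}\quad A:=\frac h2\Big(\frac hs-1\Big). \]
Since the norm of $\Delta$ is a nonzero integer, some conjugate satisfies $|\Delta'|\geq 2^A$.
Hadamard's inequality gives $|\Delta'|\leq h^{h/2}\prod_i\|g_i\|$, and the result follows.
\end{proof}

The critical orbit supplies many admissible functions of small norm.

\begin{lemma}
\label{lemma:basis}
For each integer $D\geq 1$, there are $bD$ linearly independent elements $\beta$ of $R_{M+2D}$ that are
admissible on $\Omega$, and for which the average of $\log\|\beta\|$ is at most $2M+D-1+\log D$.
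\end{lemma}

\begin{proof}
For $\varepsilon_j\in\{0,1\}$, the product $\prod_{j=0}^{k_i-1}z_{i,j}^{\varepsilon_j}$ is a monic polynomial
in $z_i$ of degree $\sum\varepsilon_j2^j$ over $\ZZ[c]$. So the squarefree monomials in the coordinates span
$\QQ(Y)$ over $\QQ(c)$. Choose a basis $\mu_1,\dots,\mu_b$ among them.

For $l\geq 0$ with binary expansion $l=\sum\varepsilon_j2^j$, let $A_l=\prod_j a_{j+1}^{\varepsilon_j}\in\ZZ[c]$.
This polynomial is monic of degree $l$, and $|A_l|\leq 2^{\sum\varepsilon_j}\leq l+1$ on $\Omega$.
The functions
\[ \beta=2^M\mu_i\cdot 4^lA_l(c), \quad\text{for } 1\leq i\leq b \text{ and } 0\leq l<D, \]
are linearly independent elements of $R_{M+2D}$. They are admissible, and
$\log\|\beta\|\leq 2M+2l+\log D$.
\end{proof}

\begin{lemma}
\label{lemma:interpolate}
Suppose that a nonzero element $\phi\in R_\delta$ vanishes on a set $T\subset\Omega$.
Then every function $T\to\CC$ is the restriction of an element of $R_{\delta+2M}\otimes\CC$.
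\end{lemma}

\begin{proof}
For $P,Q\in Y(\CC)$, define
\[ \Theta(P,Q):=\prod_{i=0}^r\bigg(\prod_{j=0}^{k_i-1}\big(z_{i,j}(P)+z_{i,j}(Q)\big)-1\bigg). \]
If $P\neq Q$ and $c(P)=c(Q)$, then $\Theta(P,Q)=0$. Indeed, $z_i(P)\neq z_i(Q)$ for some $i$, and
multiplying the identities $f_c(y)-f_c(y')=(y+y')(y-y')$ around the $i$-th cycle shows that the $i$-th
factor vanishes. (This is the product identity of \cite{Ben01}.)
The function $J(Q):=\Theta(Q,Q)$ is congruent to $1$ modulo $2$ on $\Omega$, so it has no zeros there. Write
\[ \Theta(P,Q)=\sum_\alpha \mu_\alpha(P)\mu'_\alpha(Q), \]
where $\mu_\alpha$ and $\mu'_\alpha$ are integer multiples of monomials whose degrees add up to at most $M$.

Suppose that $g\in\CC(Y)$ has no poles over finite values of $c$ on the normalization of $Y$, and that
$g=O(|c|^{\gamma/2})$ as $c\to\infty$. We claim that $Jg\in R_{\gamma+M}\otimes\CC$.
Summing $g(P)\Theta(P,Q)$ over a general fiber of $c$ gives
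\[ Jg=\sum_\alpha\Tr_{\CC(Y)/\CC(c)}(g\mu_\alpha)\,\mu'_\alpha .\]
The trace is a polynomial in $c$ of degree at most $(\gamma+\deg\mu_\alpha)/2$. Since $c\in R_2$, the claim follows.

Now fix $P\in T$, and let $c_0=c(P)$. Since $Y$ is absolutely irreducible, $\phi$ vanishes at $P$ to some
finite order $\ell\geq 1$. Let $P(c)$ be the local branch of $Y$ through $P$, and let $\tau_\alpha\in\CC[c]$
be the Taylor polynomial of $\mu_\alpha(P(c))$ at $c_0$ of degree less than $\ell$. Define
\[ \Psi:=(c-c_0)^{-\ell}\sum_\alpha\tau_\alpha(c)\mu'_\alpha\in\CC(Y). \]
Along any local branch $Q(c)$ over $c_0$, the sum is congruent to $\Theta(P(c),Q(c))$ modulo $(c-c_0)^\ell$.
Hence $\Psi$ has a pole of order exactly $\ell$ at $P$, and no other pole over a finite value of $c$.
Also, $\Psi=O(|c|^{M/2})$. By the claim, $J\phi\Psi\in R_{\delta+2M}\otimes\CC$.
This function is nonzero at $P$ and vanishes on the rest of $T$.
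\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
Since $M\geq n$, we have $m\geq 8$, and therefore
\begin{equation}
\label{eq:Nlarge}
N\geq(2^{m-1}-1)n\geq 127\cdot 2^{m-8}n\geq 127M .
\end{equation}
By equation~\eqref{eq:size} and Proposition~\ref{prop:packets}(b), there are $b/2$ packets.
If $\Gamma$ is not transitive, then some orbit $T$ consists of $s\leq b/4$ packets.

Take the functions of Lemma~\ref{lemma:basis} with $D=6M$. If their restrictions to $T$ were linearly
independent, Proposition~\ref{prop:det} would give
\[ 4D\leq 1+M+\log D+2(2M+D-1+\log D). \]
This says that $7M+1\leq 3\log(6M)$, which is false for every $M\geq 1$.
So a nonzero element of $R_{13M}$ vanishes on $T$.

By Lemma~\ref{lemma:interpolate}, there are $Ns$ monomials of degree at most $15M$ in the functions
$2z_{i,j}$ whose restrictions to $T$ are linearly independent. Each has norm at most $4^{15M}$.
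Since $s\leq 2^{M-2}$, Proposition~\ref{prop:det} gives
\[ N\leq 1+\log(Ns)+60M\leq 61M+\log N\leq 61M+\frac N2 .\]
Thus $N\leq 122M$, contradicting \eqref{eq:Nlarge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Galois}\textup{(a)}]
We have $M\leq n+\kappa=2^{m-8}n$. Adjoining $z_0=p_0$ turns two given tuples into points
$P,P'\in\Omega$ of position $0$. By Theorem~\ref{thm:transitive}, $P'$ is a Galois conjugate of $F^j(P)$
for some $j\geq 0$. Comparing positions gives $n\mid j$, and Proposition~\ref{prop:packets}(c) finishes the proof.
\end{proof}

\begin{remark}
The conclusion fails without some restriction on the type or the periods. For $c_0=-2$, which has type $(2,1)$,
the points of exact period $3$ form two Galois orbits, those of $2\cos(2\pi/7)$ and $2\cos(2\pi/9)$.
\end{remark}

\section{Periodic points of small degree}
\label{sec:small}

Theorem~\ref{thm:Galois}(a) says nothing about periods larger than $\kappa$. To treat them, we show that
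admissible functions of small norm come from rational functions.
In this section, $Y$, $\Omega$, and $R_\delta$ refer to the case $r=0$. Thus $M=n$, and $F^n$ is the identity on $Y$.

Fix an integer $\delta$ with $2\leq\delta<N/3$. We say that a function $\xi$ on $\Omega$ is \emph{represented} by
$\hat\xi=\psi/\phi\in\QQ(Y)$ if $\phi,\psi\in R_\delta$, with $\phi\neq 0$, and $\phi\xi=\psi$ on $\Omega$.

\begin{lemma}
\label{lemma:hat}
A function has at most one representative. If $\xi_1,\xi_2,\xi_3$ are all represented, and if
$\xi_3=\xi_1+\xi_2$ or $\xi_3=\xi_1\xi_2$, then their representatives satisfy the same relation.
If $\xi$ is represented, then $\xi=\hat\xi$ at more than two thirds of the points of $\Omega$.
\end{lemma}

\begin{proof}
After clearing denominators, each asserted identity says that an element of $R_{3\delta}$ that vanishes
on $\Omega$ is zero. This follows from \eqref{eq:zeros}. The last statement is \eqref{eq:zeros} applied to $\phi$.
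\end{proof}

\begin{prop}
\label{prop:algebraize}
Let $H\geq 0$ be an integer with $15n+2H\leq\delta$. Then every admissible function $\xi$ on $\Omega$ with
$\|\xi\|\leq 2^H$ is represented.
\end{prop}

\begin{proof}
Take the functions $\beta$ of Lemma~\ref{lemma:basis} with $D=7n+H$. They lie in $R_\delta$.
If the $2bD$ functions $\beta$ and $\xi\beta$ were linearly independent on $\Omega$, which has $b/2$ packets,
then Proposition~\ref{prop:det} would give
\[ 4D\leq 2+n+\log D+2(2n+D-1+\log D)+H .\]
This says that $D+2n\leq 3\log D$, which is false because $D\geq 7$.
Hence $\phi\xi=\psi$ on $\Omega$ for some $\phi,\psi\in R_\delta$, not both zero.
By \eqref{eq:zeros}, we cannot have $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Galois}\textup{(b)}]
Let $e=[K(z):K]$. Since $m\geq 9$, we have $n\leq\kappa$. By part (a), it therefore suffices to prove that
$k\leq\max\{n,e\}$. Set $H=5e$ and $\delta=15n+10e$. As in \eqref{eq:Nlarge}, we have
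$N\geq 127(n+\kappa)\geq 127(n+e)>3\delta$.

\smallskip

\textbf{A polynomial with admissible coefficients.}
Let $T$ be the $\Gamma$-orbit of $(p_0,z)$ among the markings with periods $(n,k)$.
Forgetting $z$ gives a $\Gamma$-equivariant map $T\to\Omega$, which is surjective by
Theorem~\ref{thm:transitive}. By Proposition~\ref{prop:packets}(c), the fiber containing $(p_0,z)$ consists of
the conjugates of $z$ over $K$. So every fiber has $e$ points.
Each packet of $T$ maps injectively into a packet of $\Omega$, because $x$ is injective on it.
As both packets have $N$ points, this map is a bijection. Thus exactly $e$ packets of $T$ lie over each
packet of $\Omega$.

For $P\in\Omega$, define
\[ \Lambda(U):=\prod(U-2y) \qquad\text{and}\qquad \Lambda^*(U):=\prod\big(U-4f_c(y)\big), \]
where $y$ runs over the fiber of $T$ above $P$. By the previous paragraph and
Proposition~\ref{prop:packets}(a), the coefficients of these polynomials are admissible functions of $P$.
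If $\xi_i$ is the coefficient of $U^{e-i}$ in $\Lambda$, then the corresponding coefficient of $\Lambda^*$ is
$2^i\xi_i\circ F$. Moreover,
\begin{equation}
\label{eq:functional}
\Lambda^*(U^2+4c)=(-1)^e\Lambda(U)\Lambda(-U).
\end{equation}

\smallskip

\textbf{Passing to the function field.}
Expand both sides of \eqref{eq:functional} in powers of $U$. All the products and partial sums that occur
are admissible. Their norms are at most $(1+8+8)^e$ on the left and $(1+4)^{2e}$ on the right, and so are at
most $2^H$. By Proposition~\ref{prop:algebraize}, they are all represented.
Let $\hat\Lambda=\sum\hat\xi_iU^{e-i}$. The function $2^i\xi_i\circ F$ is represented by $2^i\hat\xi_i\circ F$,
and $4c$ is represented by itself. By Lemma~\ref{lemma:hat}, identity~\eqref{eq:functional} holds for
the representatives.

Write $\hat\Lambda^F$ for the result of applying $F$ to the coefficients of $\hat\Lambda$, and let
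$2\zeta_1,\dots,2\zeta_e$ be the roots of $\hat\Lambda$ in an algebraic closure of $\QQ(Y)$.
The identity says that the roots of $\hat\Lambda^F$ are the $2f_c(\zeta_i)$.
Since $F$ fixes $c$, we may apply powers of $F$ to the identity, and we find that the roots of
$\hat\Lambda^{F^n}=\hat\Lambda$ are the $2f_c^n(\zeta_i)$. So $f_c^n$ permutes the $\zeta_i$, and they are periodic.

Suppose that $\zeta_i$ has exact period $k'\neq n$. By Theorem~\ref{thm:Bousch}, it has $\nu(k')$ conjugates over
$\QQ(Y)=\QQ(c,x)$, whence $k'\leq\nu(k')\leq e$. Therefore $\hat\Lambda(2Z)$ divides a power of
\begin{equation}
\label{eq:product}
\prod_{k'\leq\max\{n,e\}}\big(f_c^{k'}(Z)-Z\big).
\end{equation}
The coefficients of $\hat\Lambda$ and of the quotient are integral over $\QQ[c]$, so they are regular at the points of $\Omega$.

\smallskip

\textbf{Specializing.}
It remains to find $P\in\Omega$ with $\xi_i(P)=\hat\xi_i(P)$ for all $i$. For then the points of $T$ above $P$,
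which have exact period $k$, are roots of \eqref{eq:product}.
For each $X\subset\{1,\dots,e\}$, the sum $\sum_{i\in X}\xi_i$ has norm at most $5^e$. By
Proposition~\ref{prop:algebraize} and Lemma~\ref{lemma:hat}, it is represented by $\sum_{i\in X}\hat\xi_i$, and the
two sums differ at fewer than a third of the points of $\Omega$.
If there were no $P$ of the desired kind, then at every point the two sums would differ for at least half
of the sets $X$. This is a contradiction.
\end{proof}

\section{Bounding the number of preperiodic points}
\label{sec:mainproof}

In this section, $c_0$ has type $(m,n)$ with $m\geq 9$, and $L$ is an extension of $K=\QQ(c_0)$ of degree at most $e$.
We write $f=f_{c_0}$ and $a_j=a_j(c_0)$, and $\Per(L)$ denotes the set of periodic points of $f$ in $L$.
The following result reduces Theorem~\ref{thm:main} to counting periodic points.

\begin{thm}
\label{thm:tails}
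Let $S=\{\pm a_j : j\geq 0\}\cup\{\pm y : y\in\Per(L)\}$. At most $8e^3$ preperiodic points of $f$ in $L$
lie outside $S$. If $L=K$, there are none.
\end{thm}

Its proof is local at $v$, and it requires four lemmas.

\begin{notation}
Let $E$, $p_j$, $w_j$, and $\pi$ be as in Section~\ref{sec:prelim}, and let $\epsilon=v(\pi)=1/q\leq 1/255$.
Let $E'$ be an extension of $E$ in $\CC_2$ of degree at most $e$, with ring of integers $\calO'$.
The value group of $E'$ is generated by $\epsilon/[E':E]$. By Lemma~\ref{lemma:inertia},
\begin{equation}
\label{eq:wsize}
\frac12\leq v(w_{m-2})\leq\frac{128}{255} \qquad\text{and}\qquad \frac14\leq v(w_{m-3})\leq\frac{64}{255}.
\end{equation}
Let $\Sigma\subset E$ consist of all periodic points of $f$ together with $a_1,\dots,a_{m-2}$.
Put $j(y)=m-1$ if $y$ is periodic, and $j(a_i)=i$ for $0\leq i\leq m-2$.
In each case, $-y$ has tail length $m-j(y)$. Finally, let $y_*=p_{m-1}=-a_{m-1}$.
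\end{notation}

\begin{lemma}
\label{lemma:taillength}
If a preperiodic point in $E'$ has tail length $\tau\geq 1$, then $2^{\tau-m}<2e$.
\end{lemma}

\begin{proof}
Call the point $z$, let $y\in E$ be the periodic point congruent to it, and put $u_i=f^i(z)-f^i(y)$.
Then $u_\tau=0$ and $u_{\tau-1}=-2f^{\tau-1}(y)$. Every periodic point other than $\pi$ is a unit, so
$v(u_{\tau-1})<2$. On the other hand,
\[ v(u_{i+1})\geq v(u_i)+\min\{1,v(u_i)\} .\]
Hence $v(u_i)<1$ and $v(u_{i+1})\geq 2v(u_i)$ for $i\leq\tau-2$.
Since $v(u_0)\geq\epsilon/e$, we obtain $2^{\tau-1}<2eq\leq 2^me$.
\end{proof}

For $1\leq t\leq m-1$, define
\[ \calV_t:=\Big\{\theta\in\calO' : v\big(2\theta-u^{2^t}\big)\geq 5/3 \text{ for some } u\in\calO'\Big\}. \]
This is an additive group: if $u^{2^t}$ and $u'^{\,2^t}$ are divisible by $2$, then
$(u+u')^{2^t}\equiv u^{2^t}\pm u'^{\,2^t}\pmod 4$. It is stable under multiplication by any element of $\calO'$
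that is a $2^t$-th power modulo $2$, and in particular by $W$.

Elements of $\calV_t$ arise as follows. Suppose that $f^t(\zeta)=y$ and $f^t(\zeta')=-y$ with $\zeta,\zeta'\in\calO'$.
Put $p=f^{t-1}(\zeta)$ and $s=f^{t-1}(\zeta')-p$. Then $(p+s)^2-p^2=-2y$, that is,
\begin{equation}
\label{eq:theta}
s^2=-2\theta, \quad\text{where}\quad \theta:=y+ps .
\end{equation}
Thus $v(s)\geq 1/2$. Squaring \eqref{eq:frob} gives $s^2\equiv(\zeta'-\zeta)^{2^t}\pmod 4$, so $\theta\in\calV_t$.
The choice $\zeta=p_{m-1-t}$ and $\zeta'=a_{m-1-t}$ shows that
\[ \theta_*:=y_*+p_{m-2}w_{m-2}\in\calV_t, \qquad\text{with}\qquad w_{m-2}^2=-2\theta_* .\]

\begin{lemma}
\label{lemma:V}
Let $d\in\calO'$ be a $2^t$-th power modulo $2$, with $v(d)\leq 3/5$. If $\calV_t$ contains an element
$d'\equiv d\pmod{d\pi^2}$, then $2^t$ divides $[E':E]$.
\end{lemma}

\begin{proof}
By \eqref{eq:frob}, the difference $y_*-\pi$ is congruent modulo $2$ to the square of an integer of $E$.
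So $\theta_*\equiv y_*\equiv\omega+\pi\pmod{\pi^2}$ for some $\omega\in W$.
Then $d'$ and $d\theta_*-\omega d'$ belong to $\calV_t$, and their valuations are $v(d)$ and $v(d)+\epsilon$.
Both are less than $2/3$. But if $\theta\in\calV_t$ and $v(\theta)<2/3$, then $1+v(\theta)$ lies in $2^t v(E'^{\times})$.
Hence $\epsilon\in 2^tv(E'^{\times})$, as required.
\end{proof}

\begin{lemma}
\label{lemma:depth}
Let $y\in\Sigma$ with $y\neq y_*$, and let $1\leq t\leq j(y)$. If $-y\in f^t(E')$, then $2^t\leq e$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the periodic $t$-th preimage of $y$ if $y$ is periodic, and let $\zeta=a_{j-t}$ if $y=a_j$.
Form $\theta\in\calV_t$ as in \eqref{eq:theta}. By \eqref{eq:frob}, the difference $d=y-y_*$ is a $2^t$-th power modulo $2$.
Either $d$ is a unit, or $y=a_j$ and $d=w_j$ for some $j\leq m-2$. We have
\[ \theta-\theta_*=d+\eta, \quad\text{where}\quad \eta=ps-p_{m-2}w_{m-2}. \]
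By Lemma~\ref{lemma:V} and \eqref{eq:wsize}, it suffices to show that $v(\eta)\geq v(d)+2\epsilon$.
Since $v(\eta)\geq 1/2$, this is clear unless $d=w_{m-2}$.

In that case $p_{m-2}=p_{m-1}$, so $n=1$ and $p=a_{m-3}=p_{m-2}+w_{m-3}$. Writing $w=w_{m-2}$, we have
\[ (s-w)^2=-2(\theta-\theta_*)-2w(s-w), \]
which has valuation at least $3/2$. Hence $\eta=w_{m-3}s+p_{m-2}(s-w)$ has valuation at least
$3/4>v(d)+2\epsilon$.
\end{proof}

\begin{lemma}
\label{lemma:few}
There are at most $e+1$ points $y\in\Sigma$ with $-y\in f(E')$.
\end{lemma}

\begin{proof}
For such a point, $-y-c_0$ is a square in $E'$. It is nonzero, because $-a_1\notin\Sigma$.
By Kummer theory, at most $e$ square classes of $E^\times$ become trivial in $E'$.
Furthermore, by Lemma~\ref{lemma:inertia} and \eqref{eq:wsize}, the only pair of distinct points $y,y'\in\Sigma$ with
$v(y-y')\geq 1/3$ is $\{a_{m-2},p_{m-2}\}$. So it suffices to show that $(y+c_0)(y'+c_0)$ is not a square in $E$
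when $v(y-y')<1/3$.

Suppose that it is. Write $y=f(p)$ and $y'=f(p')$ with $p,p'\in E$. Then
\[ (2y-p^2)(2y'-p'^2)=(y+c_0)(y'+c_0)=(pp'+s)^2 \]
for some integer $s$ of $E$. Therefore $s^2=-2\theta$, where
\[ \theta=yp'^2+y'p^2+pp's-2yy'\equiv c_0(p+p')^2+pp's \pmod 2 .\]
Thus $v(s)\geq 1/2$, and $\theta$ lies in the group $\calV_1$ attached to the field $E$ itself. So does
$d':=\theta-(p+p')^2\theta_*$. Set $d=(p+p')^2(c_0-y_*)$. Then $v(d'-d)\geq 1/2$, and $d$ is a square modulo $2$
by \eqref{eq:frob}. Now $(p+p')^2\equiv y-y'\pmod 2$, while $c_0-y_*$ is either a unit or equal to $w_1$.
Hence $v(d)+2\epsilon<1/3+4\epsilon<1/2$. Lemma~\ref{lemma:V} now says that $2$ divides $[E:E]$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
Take $E'=EL$. The set $S$ consists of $0$ and the points $\pm y$ with $y\in\Sigma\cap L$.
All preimages of the points of $\Sigma\cap L$, and of $-y_*=a_{m-1}$, lie in $S$.

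Let $z\in L$ be a preperiodic point outside $S$, and let $t\geq 1$ be least with $f^t(z)\in S$.
Then $f^t(z)=-y$, where either $y=a_0=0$, or $y\in\Sigma$ and $y\neq y_*$. Write $j=j(y)$.
We have $2^{\min\{t,j\}}\leq e$, by Lemma~\ref{lemma:depth} if $j\geq 1$ and trivially if $j=0$.
Since $z$ has tail length $t+m-j$, Lemma~\ref{lemma:taillength} gives $2^{\max\{t-j,0\}}<2e$. Multiplying, we obtain
\[ 2^t<2e^2 .\]
This is impossible for $e=1$. In general, there are at most $e+1$ choices for $y$, because $y_*$ is among the points
counted in Lemma~\ref{lemma:few}. Each choice accounts for at most $2^t$ points $z$ for a given $t$, and so for at most
$4e^2$ points altogether. The total is at most $4e^2(e+1)\leq 8e^3$.
\end{proof}

It remains to combine this with Theorem~\ref{thm:Galois}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\#S=2m-3+2\,\#\Per(L)$, Theorem~\ref{thm:tails} shows that $f$ has at most
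\begin{equation}
\label{eq:total}
2m+2\,\#\Per(L)+8e^3
\end{equation}
preperiodic points in $L$.

First suppose that $e\leq\kappa$. Let $z\in\Per(L)$ have exact period $k$ and lie outside the postcritical cycle.
By Theorem~\ref{thm:Galois}(b), there are at most $e$ points of exact period $k$ outside that cycle. In particular, $k\leq e$.
Hence $\#\Per(L)\leq n+e^2$, and \eqref{eq:total} is at most $2(m+n)+2e^2+8e^3$. This gives both bounds of part (b)
in this case.

The case $e=1$ is included, since $\kappa\geq 1$. There $k=1$, and only one of the two fixed points lies outside the
postcritical cycle. Thus $n=1$ and $z=1-a_m$. Part (a) now follows from Theorem~\ref{thm:tails}.

Finally, suppose that $e>\kappa$, so that $n<e$. By \eqref{eq:frob}, we have
$c_0^{2^n}\equiv a_{n+1}-a_n\equiv c_0\pmod{\mm}$. So the conjugates of $c_0$ over $\QQ_2$ lie in at most $n$ residue classes.
By Lemma~\ref{lemma:inertia}, the field $\QQ_2(c_0)$ then has degree at most $nq$ and ramification index $q$.
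Hence the residue field of $L$ at $v$ has at most $2^{ne}\leq 2^{e^2}$ elements.
By Lemma~\ref{lemma:periodic}, we have $\#\Per(L)\leq 2^{e^2}$, and part (b) follows from \eqref{eq:total}.
\end{proof}

\end{document}
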